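\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\pparagraph}[1]{\vspace{0.07in}\noindent\emph{#1}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\present}{\textsc{Present}}
\newcommand{\absent}{\textsc{Absent}}

\title{Buffer Trees, Determinism,\\ and the Dictionary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A write-optimized dictionary keeps its keys in remote storage, which is accessed
$B$ keys at a time, and spends far less than one access per insertion. Buffer
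trees and log-structured merge trees do so deterministically: for lookup cost
$t_q$, they pay $O(\frac1B\log_{t_q}n)$ per insertion. Iacono and
P\u{a}tra\c{s}cu showed that hashing does exponentially better. By moving short
fingerprints instead of keys, their dictionary pays $O(\frac1B\log\log n)$ per
insertion and $O(\log n)$ per lookup.

This paper proves that no deterministic dictionary shares in this gain. In the
cell-probe model, under standard relations among the parameters, every
deterministic dictionary with lookup cost $t_q\ge\log n$ pays
$\Omega(\frac1B\log_{t_q}n)$ per insertion. Buffer trees match the bound for all
$t_q$ from $\log^{1+\gamma}n$ to $n^\gamma$. At the insertion cost of hashing,
deterministic lookups cost $n^{\Omega(1/\log\log n)}$.

The bound uses only insertions and negative lookups, and it places no
restriction on how keys are encoded. It holds for amortized lookups, so it also
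covers dictionaries that adapt to their false positives. Adaptivity therefore
cannot take the place of randomness.
\end{abstract}

\section{Introduction}

A \defn{dictionary} stores a set of at most $n$ keys and answers membership
queries. A large dictionary lives in remote storage, such as a disk, where one
access transfers $B$ keys. Only a small part of it fits in local memory.

Dictionaries avoid remote accesses by working with summaries of their keys. A
Bloom filter~\cite{Bloom70}, or any other approximate membership query data
structure (AMQ), summarizes a set in a few bits per key. A negative lookup can
skip every part of the dictionary whose summary rejects it. The price is that
summaries have false positives.

Bender, Farach-Colton, Goswami, Johnson, McCauley, and Singh~\cite{BFGJMS18}
asked whether these savings survive an adversary who seeks out false positives.
Their broom filter repairs each false positive when it occurs, and keeps its
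error rate on every sequence of queries. It has two defenses: it adapts, and its
hash functions are random and private. This paper asks how much a dictionary can
gain from summaries if it keeps the first defense and gives up the second.

\pparagraph{Write-optimized dictionaries.}
The question matters most when even an AMQ for the whole set is too large for
local memory. Suppose that local memory has size about $\sqrt n$ and that lookups
must cost $\log^{O(1)}n$ accesses. Buffer trees~\cite{Arge03} and log-structured
merge trees~\cite{ONeil96} then rewrite each key $\Theta(\log n/\log\log n)$
times at best.

Iacono and P\u{a}tra\c{s}cu~\cite{IP12} reduced this overhead to
$O(\log\log n)$. Their dictionary writes the keys to a log and afterward merges
only short pieces of their hashes. Conway, Farach-Colton, and
Shilane~\cite{CFS18} obtained the same bounds with a tree of filters. Both
constructions use randomness to keep false positives rare.

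Earlier cell-probe lower bounds for this problem~\cite{YZ10,VZ10,IP12} hold for
randomized dictionaries too, so they cannot say whether this randomness is
needed. They are consistent with a deterministic dictionary that has constant
overhead and logarithmic lookup cost.

\pparagraph{Deterministic dictionaries.}
We prove that a deterministic dictionary with lookup cost $t_q\ge\log n$ has
overhead $\Omega(\log n/\log t_q)$; see Theorem~\ref{thm:main}. The dictionary
may split, hash, and mix its keys in any way. It may use unlimited computation,
for example to search for a hash function that suits the keys it has seen. It
may also reorganize itself during a slow lookup and amortize the cost. Even with
these freedoms, it does asymptotically no better than a buffer tree, which only
compares keys and moves them whole.

\pparagraph{Why false positives are expensive.}
Divide a stretch of insertions into $K$ consecutive parts, where $K$ is
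polynomial in $t_q$ and the key length. Suppose that the dictionary reads back
only a small fraction of the information inserted in each part. What it has read
is then a summary of that part, and the summary has false positives. Our
adversary arranges that the same keys are false positives of many parts. A
lookup for such a key has to visit all of those parts. The dictionary can end
the attack only by reading back a constant fraction of the data.

The adversary spends little of its freedom in choosing keys on this attack. It
can therefore mount the attack at all $\Theta(\log_K n)$ time scales at once,
and the costs add up.

\pparagraph{The main obstacle.}
No fixed input distribution can prove the theorem, because a randomized
dictionary handles every such distribution cheaply. The adversary must instead
choose its keys in response to what the dictionary reads. Meanwhile, the
dictionary can work out which keys are under attack and inspect a few of the
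suspicious insertions. If one inspection shows that an attacked key is really
present, then all the false positives for that key are wasted. The adversary has
to evade every inspection, keep most of its other false positives, and leave
almost all of the input's entropy for the other time scales.
Sections~\ref{sec:thick} and~\ref{sec:pool} show how to meet these three
requirements together.

\pparagraph{A note on optimality.}
For keys of $\Theta(\log n)$ bits, the lower bound of~\cite{IP12} shows that
buffer trees are optimal when the overhead is at least $\log^{1+\gamma}n$. Our
bound shows that they are optimal among deterministic dictionaries when the
lookup cost is at least $\log^{1+\gamma}n$. Between these ranges both quantities
are $\log^{1+o(1)}n$, and a gap of a factor $O(\log\log n)$ remains.

\section{Preliminaries}\label{sec:model}

Keys come from $\calU=\{0,1\}^w$, and $u=2^w$. Logarithms are base $2$. A vector
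of keys \defn{avoids} a set if none of its entries lies in the set.

\begin{definition}[\defn{Dictionaries}]
A deterministic dictionary has a \defn{local state} of $M$ bits and a
\defn{remote state} of $2^w$ cells, each of $Bw$ bits. It starts in a fixed
state and supports any sequence of the following operations that contains at
most $n$ insertions.
\begin{itemize}
\item \textsc{Insert}$(x)$ adds $x$ to the stored set.
\item \textsc{Lookup}$(x)$ returns \present\ if $x$ has been inserted, and
\absent\ otherwise.
\end{itemize}
Either operation may change both states. It does so through \defn{probes}, each
of which reads one cell and then overwrites it. Every step is an arbitrary
function of the operation, the local state at the start of the operation, and
the contents that the operation has read so far.
\end{definition}

Insertions are blind, as in buffer trees and in~\cite{IP12}: the caller does not
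check first whether the key is present, so a key may be inserted more than once.
Without loss of generality, an operation halts no matter what it reads.

\pparagraph{Cost model.}
Only probes are charged. A dictionary has \defn{insertion cost} $t_u$ and
\defn{lookup cost} $t_q$ if every sequence with at most $n$ insertions and
$\ell$ lookups makes at most $t_un+t_q\ell$ probes. The usual worst-case and
amortized guarantees imply this one.

\pparagraph{Parameters.}
Throughout, $n$ exceeds a sufficiently large absolute constant, and
\begin{equation}\label{eq:assume}
w\ge 64\log n,\qquad B\ge w^3,\qquad M\ge Bw .
\end{equation}
Thus polynomial universes and polylogarithmic cells are covered. We make no
attempt to optimize constants.

\section{Results}

Our main result is the following lower bound.

\begin{theorem}\label{thm:main}
For every deterministic dictionary and every integer $q\ge1$, there is a
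sequence of at most $n$ insertions and some number $\ell$ of negative lookups on
which the dictionary makes at least
\[
q\ell+2^{-22}\cdot\frac nB\cdot
\left\lfloor\frac{\log\bigl(n/(w^2M)\bigr)}{\log(2^{13}w^4q)}\right\rfloor
\]
probes.
\end{theorem}

To compare it with known upper bounds, fix a constant $\gamma>0$. Call the
parameters \defn{standard} if, in addition to~\eqref{eq:assume}, they satisfy
$w\le\log^{O(1)}n$ and $n^\gamma Bw\le M\le n^{1-\gamma}$. For standard
parameters the following are known~\cite[Theorems 1 and 2]{IP12}.
\begin{itemize}
\item For $2\le f\le n^\gamma$, buffer trees, which are deterministic, achieve
$t_u=O(\frac1B\log_f n)$ and $t_q=O(f\log n)$.
\item A Las Vegas dictionary achieves $t_u=O(\frac1B\log\log n)$ and
$t_q=O(\log n)$ with high probability.
\end{itemize}

\begin{corollary}\label{cor:tight}
For standard parameters and $\log^{1+\gamma}n\le t_q\le n^\gamma$, the optimal
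insertion cost of a deterministic dictionary with lookup cost $t_q$ is
\[
\Theta\!\left(\frac1B\cdot\frac{\log n}{\log t_q}\right).
\]
Moreover, a deterministic dictionary with $t_q=\log^{O(1)}n$ has
$t_u=\Omega(\frac{\log n}{B\log\log n})$, and one with
$t_u=O(\frac{\log\log n}{B})$ has $t_q\ge n^{\Omega(1/\log\log n)}$.
\end{corollary}

\begin{proof}
For the upper bound take $f=\Theta(t_q/\log n)$. With
$q=\lceil\max\{t_q,\log n\}\rceil$, Theorem~\ref{thm:main} gives
$1+Bt_u=\Omega(\log n/\log q)$. Also $Bt_u=\Omega(1)$, because the local state
and the probed cells must distinguish $\binom un\ge2^{nw/2}$ sets. All the lower
bounds follow.
\end{proof}

A Las Vegas dictionary becomes deterministic once its random string is fixed.
Theorem~\ref{thm:main} therefore applies to it whenever the adversary knows that
string. Our adversary is computationally unbounded, and the theorem makes no
claim about coins that the adversary cannot predict.

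\section{Forcing False Positives: Thick Sets}\label{sec:thick}

This section and the next concern a single batch of $k$ insertions. We view the
batch as a vector $X\in V^k$ and call its coordinates \defn{slots}. Here
$V\subseteq\calU$ has size $v\ge u/2$, and $k$ is a multiple of $w^2$ with
$w^2M\le k\le n/(256w^2)$. Set
\[
\theta=u^{7/8},\qquad \theta_0=u^{5/8},\qquad \Delta=u^{1/16}.
\]
We use the inequalities $w\le k\le n\le u^{1/64}$ without further comment.

The adversary maintains a set of candidates for $X$ in which most slots can
still be changed. We first define these sets. We then show how to reveal one bit
about $X$ while keeping $X$ almost uniformly distributed.

\subsection{Frames}

Let $C\subseteq V^I$ for a set $I$ of slots. The \defn{density} of $C$ is
$\dens(C)=|C|/v^{|I|}$, and $C|_J$ is its projection onto $J\subseteq I$. A
\defn{line} of $C$ in direction $j\in I$ is a maximal nonempty set of its
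elements that agree outside slot $j$. Following Raz and McKenzie~\cite{RM99},
call $C$ \defn{$t$-thick} if all of its lines have at least $t$ elements. Every
projection of a $t$-thick set is $t$-thick. The next lemma is essentially
theirs.

\begin{lemma}\label{lem:rm}
For every nonempty $C\subseteq V^I$ there are $F\subseteq I$ and a
$\theta$-thick set $R\subseteq C|_{I\setminus F}$ with
$\dens(R)\ge\frac12\Delta^{|F|}\dens(C)$.
\end{lemma}

\begin{proof}
Project away one slot at a time, as long as some slot multiplies the density by
at least $\Delta$. Let $D$ be the result. It has fewer than $\Delta|D|/v$ lines
in each direction. Now repeatedly delete any line that has fewer than $\theta$
remaining elements. Each line is deleted at most once, so at most
$k\theta\Delta|D|/v\le|D|/2$ elements are lost. Let $R$ be what remains.
\end{proof}

\begin{definition}
A \defn{frame} is a pair $(A,I)$, where $A\subseteq V^k$ is nonempty, projection
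onto $I$ is injective on $A$, and $A|_I$ is $\theta$-thick. The slots in $I$ are
\defn{free}.
\end{definition}

When we speak of lines, thickness, or density inside a frame, we identify $A$
with $A|_I$. A slot that is not free need not be constant on $A$. It is some
function of the free slots.

Partition $\calU$ once and for all into $n^3$ \defn{colors} of size at most
$2u/n^3$. Colors let us keep the non-free slots away from a small set of keys
that has not been chosen yet.

\begin{lemma}\label{lem:partition}
Every $\Omega\subseteq V^k$ contains disjoint frames that cover all but
$3\cdot2^{-k/20}u^k$ of its elements. Each of these frames has at least $k/2$
free slots and density at least $2^{-k/20}$, and each of its non-free slots has
constant color.
\end{lemma}

\begin{proof}
We process pairs $(A,I)$ with injective projection, starting from
$(\Omega,[k])$. Repeatedly delete lines with fewer than $\theta$ remaining
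elements. What is left, if nonempty, is a frame. Label each deleted element by
the direction $j$ of its line, its rank in that line, and the color of its slot
$j$. Elements with the same label have distinct projections onto
$I\setminus\{j\}$. Recurse on each label class with the slot set
$I\setminus\{j\}$.

There are at most $k\theta n^3\le v/8$ labels, so at most $(v/8)^d$ frames have
exactly $d$ non-free slots. The frames of density below $2^{-k/20}$ thus contain
at most $\sum_d8^{-d}2^{-k/20}v^k\le2\cdot2^{-k/20}u^k$ elements. The frames
with $d>k/2$ contain at most $\sum_{d>k/2}8^{-d}v^k\le2^{-k/20}u^k$ elements.
Discard both kinds.
\end{proof}

\subsection{Revealing One Bit}

\pparagraph{Lifts.}
For each slot $j$, let $Z_j$ be an infinite list of independent uniform keys
from $V$. The lists are independent, and $Z$ denotes all of them. Whenever a
slot stops being free, it takes its value from its list.

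Precisely, let $C\subseteq V^I$ be $\theta_0$-thick, let $F\subseteq I$, and let
$y\in C|_{I\setminus F}$. The \defn{lift} of $y$ into $C$ fills in the slots
$j\in F$ in increasing order. Slot $j$ receives the first entry of $Z_j$ with
which the partial vector still extends to an element of $C$. By thickness, at
least $\theta_0$ keys qualify at each step.

\pparagraph{Moves.}
A \defn{move} $a$ from a frame $(A,I)$ consists of a $\theta_0$-thick set
$C_a\subseteq A$, a set $F_a\subseteq I$, a nonempty $\theta$-thick set
$R_a\subseteq C_a|_{I\setminus F_a}$, and a weight $\varepsilon_a>0$. It leads
to the frame $(A_a,I\setminus F_a)$, where $A_a$ consists of the lifts into
$C_a$ of the elements of $R_a$. The set $A_a$ depends on $Z$, but its size and
density do not. We measure progress with the potential
\[
\Psi(A,I)=\frac{|A|}{\sqrt{\Delta^{|I|}\dens(A)}} .
\]

\begin{lemma}\label{lem:bit}
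Let $(A,I)$ be a frame and let $g:A\to\{0,1\}$. There are finitely many moves,
and for each $X\in A$ a probability distribution $(\sigma_a(X))_a$ on them, none
of which depend on $Z$, such that:
\begin{enumerate}
\item[(i)] Each move is either an \defn{answer}, for which $g$ is constant on
$C_a$, or a \defn{retreat}, for which $|F_a|=1$.
\item[(ii)] If $\sigma_a(X)>0$, then $X|_{I\setminus F_a}\in R_a$. For each
$y\in R_a$, the sum of $\sigma_a(X)$ over all $X$ that project to $y$ is at most
$\varepsilon_a$.
\item[(iii)] $\sum_a\varepsilon_a\Pr_Z[X\in A_a]\le1+u^{-1/8}$ for every
$X\in A$.
\item[(iv)] $\sum_a\varepsilon_a\Psi(A_a,I\setminus F_a)\le8\,\Psi(A,I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $j\in I$ create a retreat with $C=A$, $F=\{j\}$,
$R=A|_{I\setminus\{j\}}$, and weight $2\theta_0$.

Next, treat each bit value $\beta$ separately. Give every $X\in g^{-1}(\beta)$
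one unit of mass, which we distribute among the moves to define $\sigma_a(X)$.
Let $C$ be the set of elements that still have mass. Repeat the following until
$C$ is empty.
\begin{itemize}
\item If $C$ has a line in some direction $j$ with fewer than $\theta_0$
elements, give all the mass on that line to retreat~$j$.
\item Otherwise $C$ is $\theta_0$-thick. Create an answer $a$ with $C_a=C$ and
with $F_a,R_a$ from Lemma~\ref{lem:rm}. Take mass
$\varepsilon_a\Pr_Z[X\in A_a]$ from each $X\in C$, where $\varepsilon_a$ is as
large as the remaining masses allow.
\end{itemize}
Each iteration removes an element from $C$, so the procedure ends. Property (i)
is immediate.

For (ii), each $y\in R_a$ has exactly one lift, so an answer takes total mass
exactly $\varepsilon_a$ from the elements that project to $y$. Retreat $j$ takes
mass from a given line of $A$ at most once for each $\beta$, and it takes less
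than $\theta_0$ each time.

For (iii), the answers contribute at most the unit mass of $X$. A retreat lifts
to a uniform element of a line of $A$, so the retreats together contribute at
most $2k\theta_0/\theta\le u^{-1/8}$.

For (iv), a retreat has $|R_a|\le|A|/\theta$ and $\dens(R_a)\ge\dens(A)$. The
retreats therefore contribute at most
$2k(\theta_0/\theta)\sqrt\Delta\,\Psi(A,I)\le\Psi(A,I)$. For an answer $a$, let
$W_a\le|C_a|$ be the total mass on $C_a$ just before $a$ is created.
Lemma~\ref{lem:rm} gives
$\dens(R_a)\ge\frac12\Delta^{|F_a|}(W_a/|A|)\dens(A)$, and hence
\[
\varepsilon_a\Psi(A_a,I\setminus F_a)\le
\Psi(A,I)\sqrt{\frac2{|A|}}\cdot\frac{\varepsilon_a|R_a|}{\sqrt{W_a}} .
\]
This answer lowers the total mass by $\varepsilon_a|R_a|$. So for each $\beta$
the last factors sum to at most $\int_0^{|A|}z^{-1/2}\,dz=2\sqrt{|A|}$. In all,
the moves contribute at most $(1+4\sqrt2)\Psi(A,I)$.
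\end{proof}

\section{Forcing False Positives: Planting a Pool}\label{sec:pool}

We keep the notation of Section~\ref{sec:thick} and add
\[
m=k/w^2,\qquad r=256w^4,\qquad T=\lfloor k/(2^{18}B)\rfloor .
\]
Note that $mr\le n$, that $TBw\le kw/2^{18}$, and that $Tw\le m/2$.

A \defn{table} on $\Omega\subseteq V^k$ assigns a function
$f_\alpha:\Omega\to\{0,1\}^{Bw}$ to each address $\alpha\in\{0,1\}^w$. It models
the cells written during the batch. A \defn{reader} is a decision tree that
adaptively examines $T$ of the values $f_\alpha(X)$. Its \defn{leaves} partition
$\Omega$.

A \defn{pool} $P$ is an array of keys from $V$ with $m$ rows and $r$ columns. We
also write $P$ for the set of these keys, and $P^+$ for the union of the colors
that meet $P$. In a \defn{random pool} the entries are independent and uniform.

A set of vectors \defn{admits} a key if one of its vectors contains that key. It
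is \defn{ambiguous} if it admits at least $m/4$ of the $mr$ entries of $P$. A
vector \defn{fools} a reader if it avoids $P$ and lies in an ambiguous leaf. In
that case the admitted entries are absent, but the reader cannot rule them out.
They are the analogue of the absolute false positives of~\cite{BFGJMS18}.

We will show that many vectors fool every reader, even a reader chosen with
knowledge of $P$. The proof rests on an imbalance. The reader receives $TBw$
bits, but it can use what it knows about $P$ only through its $Tw$ address bits.

\subsection{A Walk Through Frames}

Fix a frame $(A_0,I_0)$ with $|I_0|\ge k/2$ and density at least $2^{-k/20}$,
and fix a table on $A_0$. For each frame and each function $g$, fix one system
of moves as in Lemma~\ref{lem:bit}.

The \defn{walk} against a reader starts in this frame, at a uniform vector
$X=G\in A_0$. It serves the reader one bit at a time. If the next requested bit
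is $g$, the walk picks a move $a$ with probability $\sigma_a(X)$ and passes to
the frame $(A_a,I\setminus F_a)$. It replaces $X$ by the element of $A_a$ that
agrees with $X$ on $I\setminus F_a$. After an answer it reports the value of
$g$. After a retreat it tries the same bit again.

The walk ends after at most $TBw+k\le kw$ moves. The frames are nested, so the
last one lies in a single leaf. The last $X$ agrees with $G$ on the slots that
are still free. Call the other slots of $I_0$ \defn{lost}.

Finally, the walk makes a \defn{sweep}. Starting from the last $X$, for each
free slot $j$ in turn, it moves to a uniform element of the current line in
direction $j$. The result is the \defn{output} $X^*$.

The walk \defn{overflows} if some lift used to form one of its frames looks
beyond the first $\lceil\sqrt u\rceil$ entries of a list. For a sequence $\pi$
of $T$ addresses, $\Pr_\pi$ refers to the reader that examines these addresses
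regardless of the answers.

\begin{lemma}\label{lem:walk}
For every $\pi$, the following hold over the choice of $Z$, $G$, and the walk.
\begin{enumerate}
\item[(a)] $\Pr_\pi[X^*=X]\le2/|A_0|$ for every $X\in A_0$.
\item[(b)] $\Pr_\pi[\text{the walk overflows or loses more than }k/1024
\text{ slots}]\le2\cdot2^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Z$, and give a sequence of moves $a_1,\dots,a_s$ the weight
$\omega=\varepsilon_{a_1}\cdots\varepsilon_{a_s}/|A_0|$. By
Lemma~\ref{lem:bit}(ii) and induction, the probability of making these moves and
arriving at any given vector is at most $\omega$. The sweep preserves the
uniform measure on a frame, so the same bound holds for $X^*$.

Hence $\Pr_\pi[X^*=X]\le\E_Z\sum\omega\cdot\mathbf 1[X\in A]$, where the sum is
over complete sequences of moves and $A$ is the last frame. A move uses only the
lists of $F_a$, and no earlier move has used them. We can therefore apply
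Lemma~\ref{lem:bit}(iii) one move at a time. This bounds the expectation by
$(1+u^{-1/8})^{kw}/|A_0|\le2/|A_0|$, which is (a).

For (b), let $d$ be the number of lost slots. Since densities are at most $1$,
repeated use of Lemma~\ref{lem:bit}(iv) gives, for every $Z$,
\[
\E\bigl[\Delta^{d/2}\bigr]\le\sum\omega|A|\Delta^{d/2}
\le8^{TBw+k}\dens(A_0)^{-1/2}\le2^{3kw/2^{18}+4k}.
\]
If $d>k/1024$, then $\Delta^{d/2}>2^{kw/2^{15}}$. By Markov's inequality this
has probability at most $2^{-k}$.

When a slot is lost, its list is fresh and is used for at most $u^k$ lifts. The
probability of overflow is thus at most
$ku^k(1-\theta_0/u)^{\sqrt u}\le ku^k\exp(-u^{1/8})\le2^{-k}$.
\end{proof}

Every trajectory against an adaptive reader has some address sequence $\pi$,
and it has the same probability against $\pi$. So for every reader, every $Z$
and $G$, and every event $\mathcal E$ about the trajectory,
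\begin{equation}\label{eq:union}
\Pr[\mathcal E\mid Z,G]\le\sum_\pi\Pr\nolimits_\pi[\mathcal E\mid Z,G].
\end{equation}
The sum has $2^{Tw}$ terms.

\subsection{Steering the Walk into the Pool}

The walk is defined without reference to the pool. We connect the two by
starting from a vector $G$ that contains many pool entries. The following lemma
finds such a start. Its failure probability is small enough for a later union
bound over everything that a batch could learn about the pool.

\begin{lemma}\label{lem:sampler}
Let $Y\subseteq V^m$ have density at least $2^{-m/4}$. With probability at least
$1-2^{-mr/64}$ over a random pool, some $y\in Y$ has $y_i$ in row $i$ for at
least $m/2$ indices $i$.
\end{lemma}

\begin{proof}
Choose $y_1,y_2,\dots$ in order, exposing row $i$ at step $i$. Track the density
of the set of completions of the current prefix within $Y$. Call a key
\emph{acceptable} if choosing it at worst halves this density.

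If less than $1/16$ of $V$ is acceptable, then by averaging some key multiplies
the density by at least $8$. Choose it and call the step a \emph{gain}.
Otherwise, if row $i$ contains an acceptable key, choose it and call the step a
\emph{hit}. Otherwise choose a key that does not lower the density and call the
step a \emph{miss}. The density stays positive, so $y\in Y$.

Given the past, a miss has probability at most $e^{-r/16}$. So there are more
than $m/4$ misses with probability at most $2^me^{-mr/64}\le2^{-mr/64}$. If this
does not happen, the numbers $a$ of hits and $b$ of gains satisfy
$a+b\ge3m/4$. The final density is at most $1$, so $3b-a\le m/4$. Hence
$a\ge m/2$.
\end{proof}

\begin{lemma}\label{lem:frame}
With probability at least $1-4\cdot2^{-mr/64}$, a random pool $P$ has the
following property. If no element of $A_0$ has a key of $P$ in a non-free slot,
then every reader is fooled by at least $(2u)^{-m}|A_0|$ elements of $A_0$.
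\end{lemma}

\begin{proof}
Fix $m$ disjoint groups of $b=\lfloor w^2/2\rfloor\ge w^2/3$ slots in $I_0$. Let
$S$ consist of one uniform slot from each group, chosen independently of
everything else. Say that the walk \emph{spoils} $S$ if it overflows or loses
more than $m/4$ slots of $S$.

If at most $k/1024$ slots are lost, the expected number of them in $S$ is at
most $m/256$. By a Chernoff bound, more than $m/4$ lie in $S$ with probability
at most $(e/64)^{m/4}\le2^{-m}$. Together with Lemma~\ref{lem:walk}(b), this
gives
\begin{equation}\label{eq:spoil}
\sum_\pi\Pr\nolimits_\pi[S\text{ is spoiled}]
\le2^{Tw}\bigl(2\cdot2^{-k}+2^{-m}\bigr)\le1/128 .
\end{equation}

\emph{There are many good starts.}
For fixed $Z$, call a pair $(S,y)$ with $y\in V^m$ \emph{good} if
\[
\Pr_G[G|_S=y]\ge u^{-m}/8\qquad\text{and}\qquad
\sum_\pi\Pr\nolimits_\pi[S\text{ is spoiled}\mid Z,\ G|_S=y]\le1/4 .
\]
The random pair $(S,G|_S)$ violates the first condition with probability at most
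$1/8$. By~\eqref{eq:spoil} and two applications of Markov's inequality, with
probability at least $3/4$ over $Z$ it violates the second with probability at
most $1/8$. Call such a $Z$ \emph{regular}. For regular $Z$, the pair $(S,G|_S)$
is good with probability at least $3/4$.

The relative entropy of $G|_{I_0}$ from uniform is at most $k/20$. Ordering each
group at random splits the groups into $b$ disjoint sets, each distributed as
$S$. By subadditivity of entropy, the relative entropy of $G|_S$ from uniform,
averaged over $S$, is at most $k/(20b)\le3m/20$.

Apply the standard inequality
$\mu(\mathcal E)\log(1/\nu(\mathcal E))\le D(\mu\|\nu)+1$. Take $\mu$ to be the
law of $(S,G|_S)$, and $\nu$ the law of $(S,y)$ with $y$ uniform. For regular
$Z$, the good pairs have $\nu$-probability at least
$2^{-(4/3)(3m/20+1)}\ge2^{-m/4}$. Hence for some $S$ the good vectors $y$ have
density at least $2^{-m/4}$.

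\emph{The pool contains a good start.}
Say that $Z$ \emph{suits} $P$ if some good pair $(S,y)$ has $y_i$ in row $i$ for
at least $m/2$ indices. By Lemma~\ref{lem:sampler}, each regular $Z$ suits all
but a $2^{-mr/64}$ fraction of the pools. By Markov's inequality, all but a
$4\cdot2^{-mr/64}$ fraction of the pools are suited by a random $Z$ with
probability at least $1/2$. Fix such a pool that satisfies the hypothesis on
non-free slots, and fix any reader.

\emph{The output fools the reader.}
The first $\lceil\sqrt u\rceil$ entries of the lists contain a key of $P$ with
probability at most $kn\lceil\sqrt u\rceil/v\le1/6$. Consider the following
events, each conditioned on the ones before it.
\begin{enumerate}
\item $Z$ suits $P$, say through $(S,y)$, and these first entries avoid $P$.
This has probability at least $1/3$.
\item $G|_S=y$. This has probability at least $u^{-m}/8$.
\item $S$ is not spoiled. By~\eqref{eq:union}, this has probability at least
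$3/4$.
\item The sweep puts no key of $P$ in a free slot. This has probability at least
$1-kn/\theta\ge1/2$.
\end{enumerate}
Suppose that all four occur. Just before the sweep, $X$ contains entries from at
least $m/2-m/4$ rows of $P$, so the leaf is ambiguous. The output avoids $P$:
outside $I_0$ by hypothesis, in the lost slots because there was no overflow,
and in the free slots by the fourth event. Thus $X^*$ fools the reader with
probability at least $u^{-m}/64$.

By~\eqref{eq:union} and Lemma~\ref{lem:walk}(a), no vector is output with
probability above $2^{Tw+1}/|A_0|$. So at least
$u^{-m}2^{-Tw-7}|A_0|\ge(2u)^{-m}|A_0|$ vectors fool the reader.
\end{proof}

The lower bound uses only the following consequence.

\begin{lemma}\label{lem:batch}
Fix any $\Omega\subseteq V^k$ and any table on $\Omega$. With probability at
least $1-4u^k2^{-4kw^2}$, a random pool $P$ has the following property. If
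$N\ge2^{-k/32}u^k$ elements of $\Omega$ avoid $P^+$, then every reader is fooled
by at least $2^{-1.5k/w}N$ elements of $\Omega$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:frame} to each of the at most $u^k$ frames given by
Lemma~\ref{lem:partition}. These frames do not depend on $P$, and
$mr/64=4kw^2$, so a union bound gives the stated probability.

The frames cover at least $N/2$ of the elements that avoid $P^+$. A frame that
contains one of them satisfies the hypothesis of Lemma~\ref{lem:frame}, because
its non-free slots have constant color. A superset of an ambiguous set is
ambiguous, so a vector that fools a reader within its frame also fools it within
$\Omega$. This gives at least $(2u)^{-m}N/2\ge2^{-1.5k/w}N$ vectors.
\end{proof}

\section{A Lower Bound on Deterministic Dictionaries}\label{sec:lower}

We now prove Theorem~\ref{thm:main}. Fix the dictionary and $q$, and set
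\[
K=32rq=2^{13}w^4q,\qquad k_h=w^2MK^h,\qquad
H=\lfloor\log_K(n/k_0)\rfloor,\qquad \kappa=2^{-21}/B .
\]
We may assume that $H\ge1$. Note that $H\le(\log n)/13\le w/800$.

We show by induction on $h$ that many batches of $k_h$ keys cost $h\kappa$
probes per key. Counting these batches is what drives the induction, since
Lemma~\ref{lem:batch} needs a dense set to start from.

\subsection{Notation and Adversary Model}

\pparagraph{Environments.}
While one batch runs, the adversary has not yet settled on the earlier keys. We
therefore run batches against an abstract past. Within a sequence of operations,
a probe is a \defn{repeat} if the sequence has already probed the same cell, and
a \defn{first probe} otherwise. A repeat reads what the sequence last wrote
there. An \defn{environment} supplies the initial local state and answers each
first probe. Its answer may be any function of the addresses of the first probes
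up to and including the current one.

The \defn{trace} of a run consists of the initial local state, the list of
addresses and answers of its first probes, and the final local state. The
operations and the trace determine the whole run. The \defn{score} of a run is
\[
\tfrac12(\#\text{probes}+\#\text{repeats})-q\cdot\#\text{lookups}.
\]

\pparagraph{Scripts.}
For $Q\subseteq\calU$, an \defn{$(h,Q)$-script} is a sequence of $k_h$
insertions of keys outside $Q$, interleaved with at most $hk_h/(Bq)$ lookups of
keys in $Q$. Its \defn{key vector} lists the inserted keys. Its trace is
\defn{light} if it has at most $k_hw/B$ first probes, and \defn{heavy}
otherwise. A run with a heavy trace has score at least
\begin{equation}\label{eq:heavy}
(w/2-h)k_h/B\ge(h+2)\kappa k_h .
\end{equation}

A trace is \defn{$(p,Q)$-realizable} if some actual history, with exactly $p$
insertions and none of a key in $Q$, produces the initial local state and the
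cell contents listed in the trace. A run of an $(h,Q)$-script is \defn{expensive
at $p$} if its score is at least $h\kappa k_h$ or its trace is not
$(p,Q)$-realizable. The second option is needed because the dictionary need not
be correct in an arbitrary environment.

\pparagraph{Choosing the pools.}
Let $V_H=\calU$. For $h=H-1,\dots,0$, we choose a pool $P_{h+1}$ in $V_{h+1}$
and set $V_h=V_{h+1}\setminus P_{h+1}^+$. Each step removes at most $2u/n^2$
keys. So $|V_h|^k\ge u^k/2$ for all $h$ and all $1\le k\le n$.

To choose $P_{h+1}$, put $k=k_h$ and $V=V_{h+1}$. Consider any $p\le n$, any $Q$
with $|Q|\le k$, and any light trace $\tau$. Let $\Omega(p,Q,\tau)\subseteq V^k$
consist of the key vectors of those $(h,Q)$-scripts that have a run with trace
$\tau$ that is expensive at $p$. For each $X$ in this set, fix one such script
$s(X)$. Let $f_\alpha(X)$ be the content that its run leaves in cell $\alpha$,
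or zero if the run does not probe $\alpha$. This defines a table.

There are at most $(n+1)(u+1)^k2^{2M+2kw^2+1}\le2^{3kw^2}$ triples
$(p,Q,\tau)$. By a union bound, some pool has the property of
Lemma~\ref{lem:batch} for all of them. Let $P_{h+1}$ be such a pool.

Write $Q_h=P_1\cup\dots\cup P_h$. Since $|P_i|\le k_i/2$, we have
$|Q_h|\le k_h$.

\pparagraph{Answering online.}
Lemma~\ref{lem:batch} yields a strategy that answers \defn{questions} $\alpha$
about a vector of $\Omega$ without first choosing the vector. For
$R\subseteq\Omega$, let $R_{\alpha,c}=\{X\in R:f_\alpha(X)=c\}$, and let
$R^\circ$ be the set of elements of $R$ that avoid the pool. Define
\[
\val_j(R)=
\begin{cases}
\min_\alpha\sum_c\val_{j+1}(R_{\alpha,c}) & \text{if } j<T,\\
|R^\circ|\cdot\mathbf 1[R\text{ is ambiguous}] & \text{if } j=T,\\
|R^\circ| & \text{if } j>T.
\end{cases}
\]
Then $\val_0(\Omega)$ is the minimum, over all readers, of the number of vectors
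that fool the reader. For all $j$ and $\alpha$ we have
$\val_j(R)\le\sum_c\val_{j+1}(R_{\alpha,c})$ and $\val_j(R)\le|R^\circ|$.

Suppose that $\val_0(\Omega)>0$. The \defn{responder} for $\Omega$ keeps the set
$R$ of vectors consistent with its answers. When it is asked $\alpha$ after $j$
earlier questions, it answers $c$ with probability proportional to
$\val_{j+1}(R_{\alpha,c})$. When the questions end, it picks a uniform element
of $R^\circ$. The value stays positive throughout, which gives the first of the
following properties. The second follows by telescoping the two inequalities
above.
\begin{enumerate}
\item[(R1)] As long as at most $T$ questions have been asked, $R$ is ambiguous.
\item[(R2)] For any fixed sequence of questions, any given answers and final
vector are produced with probability at most $1/\val_0(\Omega)$.
\end{enumerate}

\subsection{Analysis}

\begin{lemma}\label{lem:induction}
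Let $0\le h\le H$ and $p+k_h\le n$. In every environment, at least
\[
N_h=\bigl(u\,2^{-4(h+1)/w}\bigr)^{k_h}
\]
vectors in $V_h^{k_h}$ are key vectors of $(h,Q_h)$-scripts whose runs are
expensive at $p$.
\end{lemma}

\begin{proof}
For $h=0$ there are no lookups, so scores are nonnegative and all of $V_0^{k_0}$
qualifies. Assume the lemma for $h$, and fix an environment $e$ and a position
$p$ for $h+1$. Write $k=k_h$, $P=P_{h+1}$, and $N=2^{-3k/w}N_h$.

\pparagraph{The attack.}
We generate a random script. It consists of $K$ scripts of height $h$, called
\defn{children}, followed by some \defn{closing lookups}. Child $i$ has position
$p_i=p+(i-1)k$. Each child is either chosen outright or represented by a trace
and a responder. We draw the coins of all $K$ potential responders independently
in advance.

A probe made after child $i$ has ended, to a cell that was last probed in child
$i$, is a question to child $i$. The responder answers it if there is one, and
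otherwise the answer is the true content. A probe to a cell that the new script
has not yet probed is passed to $e$. A trace lists every cell that its run
probes, so we can apply these rules without knowing the keys of the represented
children.

Suppose that children $1,\dots,i-1$ have been handled. With the coins fixed,
these rules and the current local state form an environment for child $i$. The
induction hypothesis gives at least $N_h$ vectors of $V_h^k$, each with a script
whose run there is expensive at $p_i$. Put the vectors with heavy traces in one
class, and classify the others by trace. In a fixed environment, a trace is
determined by its addresses and its final local state. So there are at most
$1+2^{kw^2/B+1+M}\le2^{1.5k/w}$ classes. Take a largest one.
\begin{itemize}
\item If it is the heavy class, choose a uniform vector from it and run its
script. Call the child \defn{heavy}.
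\item If it is the class of a light trace $\tau$, carry out the first probes of
$\tau$, adopt its final local state, and start a responder for
$\Omega_i=\Omega(p_i,Q_h,\tau)$. The class lies in $\Omega_i$, avoids $P^+$, and
has at least $2^{-1.5k/w}N_h\ge2^{-k/32}u^k$ elements. By the choice of $P$, we
have $\val_0(\Omega_i)\ge N$.
\end{itemize}

Next come the closing lookups. A child is \defn{active} if it has a responder
that has received at most $T$ questions. While at least $K/2$ children are
active, do the following. By (R1) and averaging over the $mr$ pool entries, some
$x\in P$ is admitted by the current sets of at least $K/(8r)=4q$ active
children. Perform \textsc{Lookup}$(x)$. If one of those children receives no
question during this lookup, \defn{abort} the loop.

Finally, each responder picks its vector $X$, and its child becomes the script
$s(X)$. This script has the recorded trace and agrees with all the answers that
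were given. Hence the run of the combined script in $e$ is exactly the run we
simulated.

Every closing lookup, except possibly the last, questions at least $4q$ children
that were active when it began. Each child is counted in this way at most $T+1$
times. So there are at most $K(T+1)/(4q)+1\le Kk/(Bq)$ closing lookups. All
inserted keys lie in $V_{h+1}$ and avoid $Q_h\cup P$. The result is therefore an
$(h+1,Q_{h+1})$-script.

\pparagraph{Every outcome is expensive.}
Suppose that its trace is $(p,Q_{h+1})$-realizable, since otherwise there is
nothing to prove. Prepend a history that realizes it. This gives an actual
execution of the dictionary, in which no key of $P$ is inserted.

We claim that the loop did not abort. Otherwise the last lookup, say for $x$,
returned \absent\ without questioning some child $i$ whose current set has a
vector $X'$ containing $x$. Replace the script of child $i$ by $s(X')$. The new
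script has the same trace, so it probes the same set of cells and ends in the
same local state. It also leaves the same content in every cell about which
child $i$ is questioned. All later operations thus run unchanged. The last
lookup still returns \absent, although $x$ has now been inserted. This
contradicts correctness.

It follows that more than $K/2$ children are heavy or received more than $T$
questions. Let $D$ be the total number of questions. There are at most $D/(4q)$
closing lookups. Each question is a repeat of the combined script that is not a
repeat within any child. Therefore
\[
\text{score}\ \ge\ \sum_{i=1}^K\text{score}(\text{child }i)+\frac D2-\frac D4 .
\]
The actual execution shows that the trace of child $i$ is
$(p_i,Q_h)$-realizable. So every child has score at least $h\kappa k$. A heavy
child contributes an additional $2\kappa k$ by~\eqref{eq:heavy}. A child with
more than $T$ questions contributes at least $(T+1)/4\ge2\kappa k$ to $D/4$. The
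total score is at least $(h+1)\kappa Kk$, as required.

\pparagraph{There are many outcomes.}
An outcome consists of the $K$ child scripts and the closing lookups. Fix a
possible outcome. Its run in $e$ determines which children are heavy, the sets
$\Omega_i$ of the other children, and all questions and answers.

For this outcome to occur, the coins of each responder must produce the
prescribed answers and final vector on the prescribed questions. These events
are independent, and by (R2) each has probability at most $1/N$. Given all the
coins and the earlier choices, each heavy child is chosen as prescribed with
probability at most $1/N$. So the outcome has probability at most $N^{-K}$, and
there are at least $N^K$ possible outcomes.

Given its key vector, an outcome is determined by the list of its at most
$HKk/B$ lookups. A lookup is described by its key, the number of insertions
before it, and the child that contains it, if any. This gives fewer than $u^2$
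possibilities per lookup. So at most $u^{2HKk/B}\le2^{Kk/w}$ outcomes share a
key vector. The number of distinct key vectors is at least
$N^K2^{-Kk/w}=N_{h+1}$.
\end{proof}

\pparagraph{Final lower bound.}
It remains to run the attack in the true environment.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:induction} with $h=H$ at positions $0,k_H,2k_H,\dots$, a
total of $\lfloor n/k_H\rfloor$ times. Each time, use the actual state of the
dictionary as the environment, and run one of the resulting scripts. No key of
$Q_H$ is ever inserted. Hence all lookups are negative and every trace is
realizable, so each script has score at least $H\kappa k_H$.

The scores sum to at least $H\kappa n/2=2^{-22}Hn/B$. Every repeat is a probe,
so they also sum to at most the number of probes minus $q\ell$.
\end{proof}

\section{Additional Related Work}

\subsection{Lower Bounds for Dictionaries}

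\pparagraph{Comparison-based dictionaries.}
Brodal and Fagerberg~\cite{BF03} proved two tradeoffs for dictionaries that only
compare and copy keys. Let the local memory hold $M'$ keys, and let insertions
cost $\delta/B$. Then some lookup costs $n/(M'(M'/B)^{O(\delta)})$. If
$\delta=O(B/\log^3n)$ and $n\ge M'^2$, some lookup also costs
$\Omega(\log_{\delta\log^2n}(n/M'))$. For standard parameters, neither bound
rules out constant $\delta$ with logarithmic lookup cost.

\pparagraph{The limits of buffering.}
In the cell-probe model, Yi and Zhang~\cite{YZ10} showed that lookup cost close
to $1$ forces insertion cost $\Omega(1)$. Verbin and Zhang~\cite{VZ10} showed
that insertion cost bounded away from $1$ from below forces
$t_q=\Omega(\log_Bn)$. Iacono and P\u{a}tra\c{s}cu~\cite{IP12} strengthened this
to $t_q=\Omega(\log n/\log(Bt_u))$. These results allow randomization, and none
of them gives a superlogarithmic lookup bound.

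\pparagraph{Determinism in internal memory.}
Dietzfelbinger et al.~\cite{DKM94} and Sundar~\cite{Sundar91} proved lower
bounds for deterministic dictionaries in restricted hashing models. A recent
preprint~\cite{Need26} shows that constant-time dynamic dictionaries need
randomness. That line of work asks whether an operation needs more than a
constant number of probes. Here an insertion uses a vanishing fraction of one
probe, and the gap in lookup cost between randomized and deterministic
dictionaries is nearly exponential.

\subsection{Adaptivity and Proof Techniques}

\pparagraph{Adaptive filters.}
Naor and Yogev~\cite{NY15} studied adversaries that look for new false
positives. The broom filter~\cite{BFGJMS18} and its
successors~\cite{LMSS21,Wen24} also handle adversaries that repeat old ones.
These structures keep at least a constant number of bits per key in local memory
and use private randomness, so Theorem~\ref{thm:main} does not conflict with
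their guarantees. The lower bound in~\cite{BFGJMS18} certifies a false positive
by exhibiting another input that leads to the same state. The replacement step
in Lemma~\ref{lem:induction} uses witnesses in the same way.

\pparagraph{Techniques.}
Charging each probe to one level of a tree over time is the information-transfer
method of P\u{a}tra\c{s}cu and Demaine~\cite{PD06}. Thickness and the projection
argument of Lemma~\ref{lem:rm} come from the simulation theorem of Raz and
McKenzie~\cite{RM99}; see also~\cite{GPW15}. Charging each piece of a
decomposition according to the mass that remains, as in
Lemma~\ref{lem:bit}(iv), follows the density-restoring partitions of
G\"o\"os, Pitassi, and Watson~\cite{GPW17}. Lifts use the correlated sampling
familiar from min-hashing~\cite{Broder97}.

\begin{thebibliography}{99}

\bibitem{Arge03} L.~Arge. The buffer tree: A technique for designing batched
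external data structures. \emph{Algorithmica}, 37(1):1--24, 2003.

\bibitem{BFGJMS18} M.~A. Bender, M.~Farach-Colton, M.~Goswami, R.~Johnson,
S.~McCauley, and S.~Singh. Bloom filters, adaptivity, and the dictionary
problem. In \emph{FOCS}, pages 182--193, 2018. arXiv:1711.01616.

\bibitem{Bloom70} B.~H. Bloom. Space/time trade-offs in hash coding with
allowable errors. \emph{Commun. ACM}, 13(7):422--426, 1970.

\bibitem{BF03} G.~S. Brodal and R.~Fagerberg. Lower bounds for external memory
dictionaries. In \emph{SODA}, 2003.

\bibitem{Broder97} A.~Z. Broder. On the resemblance and containment of
documents. In \emph{Compression and Complexity of Sequences}, 1997.

\bibitem{Need26} Constant-time dynamic dictionaries need randomness. Preprint,
arXiv:2612.15100, 2026.

\bibitem{CFS18} A.~Conway, M.~Farach-Colton, and P.~Shilane. Optimal hashing in
external memory. In \emph{ICALP}, 2018. arXiv:1805.09423.

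\bibitem{DKM94} M.~Dietzfelbinger, A.~Karlin, K.~Mehlhorn, F.~Meyer auf der
Heide, H.~Rohnert, and R.~E. Tarjan. Dynamic perfect hashing: Upper and lower
bounds. \emph{SIAM J. Comput.}, 23(4):738--761, 1994.

\bibitem{GPW15} M.~G\"o\"os, T.~Pitassi, and T.~Watson. Deterministic
communication vs.\ partition number. In \emph{FOCS}, 2015.

\bibitem{GPW17} M.~G\"o\"os, T.~Pitassi, and T.~Watson. Query-to-communication
lifting for BPP. In \emph{FOCS}, 2017.

\bibitem{IP12} J.~Iacono and M.~P\u{a}tra\c{s}cu. Using hashing to solve the
dictionary problem (in external memory). In \emph{SODA}, 2012. arXiv:1104.2799.

\bibitem{LMSS21} D.~J. Lee, S.~McCauley, S.~Singh, and M.~Stein. Telescoping
filter: A practical adaptive filter. In \emph{ESA}, 2021. arXiv:2107.02866.

\bibitem{NY15} M.~Naor and E.~Yogev. Bloom filters in adversarial environments.
In \emph{CRYPTO}, 2015. arXiv:1412.8356.

\bibitem{ONeil96} P.~O'Neil, E.~Cheng, D.~Gawlick, and E.~O'Neil. The
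log-structured merge-tree (LSM-tree). \emph{Acta Informatica}, 33(4):351--385,
1996.

\bibitem{PD06} M.~P\u{a}tra\c{s}cu and E.~D. Demaine. Logarithmic lower bounds
in the cell-probe model. \emph{SIAM J. Comput.}, 35(4):932--963, 2006.

\bibitem{RM99} R.~Raz and P.~McKenzie. Separation of the monotone NC hierarchy.
\emph{Combinatorica}, 19(3):403--435, 1999.

\bibitem{Sundar91} R.~Sundar. A lower bound for the dictionary problem under a
hashing model. In \emph{FOCS}, 1991.

\bibitem{VZ10} E.~Verbin and Q.~Zhang. The limits of buffering: A tight lower
bound for dynamic membership in the external memory model. In \emph{STOC}, 2010.

\bibitem{Wen24} R.~Wen, H.~McCoy, D.~Tench, G.~Tagliavini, M.~A. Bender,
A.~Conway, M.~Farach-Colton, R.~Johnson, and P.~Pandey. Adaptive quotient
filters. arXiv:2405.10253, 2024.

\bibitem{YZ10} K.~Yi and Q.~Zhang. On the cell probe complexity of dynamic
membership. In \emph{SODA}, 2010.

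\end{thebibliography}

\end{document}
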